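\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand\Capa{\operatorname{Cap}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}

\begin{document}
\title{Power-law bounds for critical loop percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\geq3$, the random walk loop soup on $\Z^d$ has no infinite cluster at its critical intensity, and the tail of the cluster volume is bounded by a power law. On $\Z^3$, critical annulus crossing probabilities stay away from one, which identifies a threshold of Chang and Sapozhnikov with the critical point.
\end{abstract}

\section{Introduction}
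Let $d\geq3$. A loop of length $n\geq2$ is a nearest-neighbour path $\ell=(x_0,\ldots,x_n)$ in $\Z^d$ with $x_n=x_0$. Its root is $x_0$ and its weight is
\[\mu(\ell)\overset{\text{def}}{=}n^{-1}(2d)^{-n}.\]
Under $\P_\alpha$, the loop soup $\omega$ is a Poisson process of loops with intensity $\alpha\mu$. Two vertices are connected if a chain of intersecting loops of $\omega$ joins them, and $\Gamma(x)$ is the cluster of $x$. Infinite clusters appear at a critical intensity $\alpha_c\in(0,\infty)$, see Le Jan and Lemaire \cite{LJL} and Chang and Sapozhnikov \cite{CS}.

We ask whether there is an infinite cluster at $\alpha_c$. As far as we know, this was open in every dimension $d\geq3$. Our first result gives a quantitative answer.
\begin{theorem}\label{thm:main}
For every $d\geq3$ there exist $\varepsilon>0$ and $C<\infty$ such that
\[\P_{\alpha_c}[|\Gamma(0)|\geq n]\leq Cn^{-\varepsilon},\qquad n\geq1.\]
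In particular, all clusters are finite at $\alpha_c$, and the one-arm probability decays polynomially for every $\alpha\leq\alpha_c$.
\end{theorem}
Chang and Sapozhnikov \cite{CS} proved polynomial decay of the one-arm probability for $\alpha$ below
\[\alpha_1\overset{\text{def}}{=}\sup_{\beta>1}\inf\Big\{\alpha:\limsup_{n\to\infty}\P_\alpha[B(0,n)\leftrightarrow\partial B(0,\lceil\beta n\rceil)]=1\Big\},\]
and left open whether $\alpha_1=\alpha_c$. Our second result settles this for $d=3$, see Remark~\ref{rem:sharp}.
\begin{theorem}\label{thm:3d}
For $d=3$ there exist an integer $\beta>1$ and $\eta>0$ such that
\[\P_{\alpha_c}[B(0,n)\leftrightarrow\partial B(0,\beta n)]\leq1-\eta,\qquad n\geq1.\]
\end{theorem}
We do not prove the analogue of Theorem~\ref{thm:3d} for $d=4$, and our exponent $\varepsilon$ is not explicit.

Lupu \cite{Lu} showed that $\alpha_c\geq1/2$ by comparison with the loop soup on the metric graph. That model is critical at $1/2$ \cite{CDL}, where it is coupled to the Gaussian free field and its one-arm probability is known up to constants, see \cite{Ga} and the references there. The comparison gives no upper bound for $\alpha>1/2$. For $d\geq5$, Betz, Drewitz, Klippel and M\"onch \cite{BDKM} showed that $\alpha_c>1/2$; they also treat the threshold for finiteness of the mean cluster size. Vogel obtained subcritical asymptotics for $d\geq5$ \cite{V1}, and logarithmic corrections for $d=4$ in part of the subcritical phase \cite{V2}. Chang \cite{Ch2} studied the supercritical phase, and Jego and Lupu \cite{JL} the Brownian model in $\mathbb R^3$. For long-range percolation with edge probabilities of order $|x-y|^{-s}$, $d<s<2d$, Berger \cite{Be} proved that critical clusters are finite and Hutchcroft \cite{Hu} proved a power-law bound. There, the number of macroscopic edges in a cube diverges with the size of the cube. The number of macroscopic loops is of order one, as in the excluded case $s=2d$.

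Our method has points in common with Chang's note \cite{Ch1} on the capacity of the random walk range. For $d=4$, he measures a random set by the probability that an independent walk hits it, and proves concentration by a second moment estimate based on the strong Markov property. We also measure unions of clusters by hitting probabilities, and bound a second moment, when $d\geq4$ (Lemmas~\ref{lem:many} and~\ref{lem:second}). Together with a fluctuation bound of Aizenman--Kesten--Newman type \cite{AKN}, this shows that if loops at one scale are very likely to be connected, then so are loops at a larger scale, with a smaller error. Hence the soup percolates. A slowly decaying volume tail would start this induction. Related bootstraps of \cite{AKN} appear in \cite{Ce,Hu}. For $d=3$ we use a result of \cite{Ch1}: a walk has capacity comparable to its diameter and is therefore easily hit. We show that long clusters inherit this property, and glue them with larger loops by the merging scheme of Benjamini and Tassion \cite{BT}, see also \cite{DGRS}. Neither argument increases $\alpha$, which is why both reach $\alpha_c$.

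\paragraph{Organization of the paper}
Section~\ref{sect:not} fixes the notation. Section~\ref{sect:4d} treats $d\geq4$ and Section~\ref{sect:3d} treats $d=3$.

\section{Notation}\label{sect:not}
\begin{itemize}
\item Intensity: we fix $\alpha\in[\alpha_c/2,\alpha_c)$ and write $\P=\P_\alpha$. All clusters are then finite. Constants $c,C$, and the meaning of ``large'', depend only on $d$. It suffices to prove both theorems uniformly in such $\alpha$, because their events are increasing and witnessed by finitely many loops, so their probabilities are left-continuous in $\alpha$.
\item Geometry: $|\cdot|$ is the supremum norm and $B(x,r)$ its closed ball. An $m$-cube is a translate of $[0,m)^d\cap\Z^d$. A number is dyadic if it is a power of $2$.
\item Simple random walk: $(X_n)$, with law $P^x$, Green function $g$ and entrance times $\tau(A)$.
\item Capacity: $\Capa(A)=\sum_{x\in A}P^x[X_n\notin A\text{ for all }n\geq1]$. The last exit decomposition and the local limit theorem \cite{LL} give, for $m\geq m_0(R)$,
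\begin{align}
P^x[\tau(A)\leq m^2]&\geq c(R)\,m^{2-d}\Capa(A)&&\text{if }A\subset B(x,Rm),\label{eq:low}\\
\textstyle\sum_{x\in z}P^x[\tau(A)<\infty]&\leq Cm^2\Capa(A)&&\text{for every $m$-cube }z.\label{eq:up}
\end{align}
\item $m$-loops: loops with length in $[4m^2,8m^2]$. Those rooted in an $m$-cube $z$ have $\alpha\mu$-mass $a_m\in[c,C]$, and $\pi_z$ is their normalized law. Under $\pi_z$, given the length, each half of the loop, read from the root, has density at most $C$ with respect to a walk from a uniform point of $z$. We write $\pi_z(A)$ for the probability that the loop meets $A$.
\item Number of sets met: for a family $\mathcal A$ of disjoint sets, $Q(\gamma)$ is the number of them met by the path $\gamma$.
\item Poisson tools: we use the Mecke formula and the BK inequality $\P[E\circ E']\leq\P[E]\P[E']$ \cite{vdB}. Here $E\circ E'$ means that the increasing events $E,E'$ are witnessed by disjoint finite sets of Poisson points.
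\end{itemize}

\section{Four and more dimensions: concentration of hitting probabilities}\label{sect:4d}
Throughout this section $d\geq4$. The proof of Theorem~\ref{thm:main} rests on five lemmas. Given a set $\mathcal M$ of loops, put $h(A)=\alpha\mu(\ell\in\mathcal M:\ell\text{ meets }A)$, and let $N(A)$ be the number of loops of $\omega$ in $\mathcal M$ that meet $A$.

\begin{lemma}\label{lem:tilt}
Let $\Gamma$ be the union of the clusters meeting a given finite set. For $0<\lambda\leq1/2$ and $v\geq0$,
\[\E\big[e^{\lambda h(\Gamma)-(\lambda+\lambda^2)N(\Gamma)};\,|\Gamma|\geq v\big]\leq\P[|\Gamma|\geq v].\]
\end{lemma}
\begin{proof}
Multiply the intensity on $\mathcal M$ by $1-\lambda$. The law of the finite family of loops meeting $\Gamma$ is then multiplied by the density $e^{\lambda h(\Gamma)}(1-\lambda)^{N(\Gamma)}$, and $\{|\Gamma|\geq v\}$ does not become more likely. Finally, $1-\lambda\geq e^{-\lambda-\lambda^2}$.
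\end{proof}

Unlike an edge, one loop can join many clusters. The next lemma controls this.

\begin{lemma}\label{lem:many}
For every family $\mathcal A$ of disjoint sets and every $M\geq3$,
\[\mu(Q\geq M)\leq CM^{-d/2}\int(Q-2)_+\,d\mu.\]
\end{lemma}
\begin{proof}
We may assume that $k=\lfloor M/24\rfloor\geq1$. Let $W=\sum_xP^x$. A loop with $Q\geq M$ has a half that meets at least $12k$ sets. Bounding the weight of the other half by the heat kernel, we get
\begin{equation}\label{eq:half}
\mu(Q\geq M)\leq C\sum_{n\text{ dyadic}}n^{-d/2}\,W[Q(X[0,n])\geq12k].
\end{equation}
On the last event, grouping the first visits to the sets in threes gives $4k$ time-disjoint arcs, each meeting its own three sets. Define the size of an arc as the maximum of its diameter and the square root of its duration. For some dyadic $s\geq1$, the $2k$ smallest arcs have size at most $2s$ and the other $2k$ have size at least $s$. Some $k$ arcs of one kind precede $k$ arcs of the other kind. By time reversal we may assume, at the cost of a factor $2$, that the small ones come first.

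Fix $s$. Let $\sigma$ be the first time at which $X[0,\sigma]$ contains $k$ time-disjoint arcs of size at most $2s$, each with its own three sets. Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time at which the walk has moved a distance at least $s/2$, or made $s^2$ steps, since $\sigma_i$. Put $J=\max\{i:\sigma_i\leq n\}$ and $u=n/s^2$. Since $P^0[\sigma_1\leq us^2]\leq Ce^{-c/u}$, we have $E^0[J^d]\leq Cu^d$. Every arc of size at least $s$ contains a time $\sigma_i$ with $i\geq1$. By the strong Markov property at $\sigma$, the contribution of $s$ to $W[Q(X[0,n])\geq12k]$ is at most
\[C\,W[\sigma\leq n]\min\{1,(u/k)^d\}.\]

Let $\gamma_i$ be the walk from time $\sigma_i$ until it has moved a distance $3s$ or made $5s^2$ steps. It contains every small arc that starts in $[\sigma_i,\sigma_{i+1})$. If it contains $j\geq1$ of our arcs, then $Q(\gamma_i)-2\geq j$. The strong Markov property and translation invariance therefore give
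\[W[\sigma\leq n]\leq k^{-1}W\Big[\sum_{i\leq J}(Q(\gamma_i)-2)_+\Big]\leq Ck^{-1}(1+u)\,W[(Q(\gamma_0)-2)_+].\]
For each even $j\in(10ds^2,40ds^2]$, given $\gamma_0$, the walk returns to $X_0$ at time $j$ with probability at least $cs^{-d}$. Hence $W[(Q(\gamma_0)-2)_+]\leq Cs^dI_s$, where $I_s$ is the $\mu$-integral of $(Q-2)_+$ over loops with these lengths. Thus \eqref{eq:half} is at most
\[C\sum_sI_s\sum_{u\text{ dyadic}}u^{-d/2}k^{-1}(1+u)\min\{1,(u/k)^d\}\leq Ck^{-d/2}\sum_sI_s.\]
The ranges of lengths for different $s$ are disjoint.
\end{proof}

We use two kinds of \emph{marks}. Either each loop of $\omega$ in $\mathcal M$ is marked with probability $q$, or the marks are single vertices forming an independent Poisson process of rate $q$. In both cases the marks form a Poisson process of finite sets. Let $\nu$ be the restriction of its intensity to a collection of finite mass, and call the marks in this collection \emph{near}. Put
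\[E_x=\{\text{the set $x$ meets a cluster containing a mark}\},\qquad Y=\int1_{E_x}\,\nu(dx).\]

\begin{lemma}\label{lem:second}
We have
\begin{align}
\E[(\E Y-Y)_+^2]&\leq C\,\E Y\log(2+\E Y),\label{eq:var}\\
\E[Y;\,Y\geq u\,\E Y]&\leq Cu^{-1/2}\,\E Y\qquad\text{if }\E Y\geq1,\ u\geq2.\label{eq:ui}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the graph whose vertices are the loops and the marks, two being adjacent if they intersect. For $\ell\in\mathcal G$, let $Q_\ell$ count the components of $\mathcal G-\ell$ that are adjacent to $\ell$ and contain a near mark. If $\ell$ is a single vertex of $\Z^d$, then $Q_\ell\leq1$. Let $Y'$ count the near marks whose component contains another mark. By the Mecke formula, $\E Y'=\E Y$.

In a minimal subtree spanning the near marks of a component, every $\ell$ with $Q_\ell\geq2$ appears with degree at least $Q_\ell$. Counting leaves, as in \cite{BuKe}, gives $\sum_\ell(Q_\ell-2)_+\leq Y'$. Apply the Mecke formula and Lemma~\ref{lem:many}, with $\mathcal A$ the clusters containing a near mark. Since $d\geq4$,
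\begin{equation}\label{eq:furc}
\E\,\#\{\ell:Q_\ell\geq M\}\leq CM^{-2}\,\E Y,\qquad M\geq3.
\end{equation}

Fix $k\geq2$. Call $x$ \emph{bad} if $E_x$ holds and is destroyed by removing some $\ell$ with $Q_\ell>k$. Let $Y_k$ be the $\nu$-measure of those $x$ for which $E_x$ holds and $x$ is not bad. If a bad $x$ is added as a mark, it is the only mark in one of the components counted by $Q_\ell$. Hence the Mecke formula and \eqref{eq:furc} give
\begin{equation}\label{eq:trunc}
\E[Y-Y_k]\leq\E\sum_\ell Q_\ell1_{Q_\ell>k}\leq C\,\E Y/k.
\end{equation}

Suppose that $E_x\cap E_y$ holds, $E_x\circ E_y$ fails, and $x$ is not bad. By Menger's theorem, removing a single $\ell\in\mathcal G$ destroys both events, and $Q_\ell\leq k$. Add $x$ and $y$ as marks. They then lie in one component that has further marks, every path from $x$ or $y$ to a further mark visits $\ell$, and $Q_\ell\leq k+2$. We count the ordered pairs of near marks with these properties. Let $\mathcal T$ be a minimal subtree spanning all marks of the component. It contains $\ell$. There are two cases.
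\begin{itemize}
\item $x$ and $y$ lie in the same component of $\mathcal T-\ell$. They are then the only marks of a branch of $\mathcal T$. Two branches containing $x$ are nested or cover $\mathcal T$, so $x$ has at most two such partners.
\item They lie in different components. Then $x$ is a leaf, and $\ell$ is the first vertex after $x$ that is a mark or has degree at least $3$. So $x$ determines $\ell$. Both $x$ and $y$ lie in components counted by $Q_\ell$ that have at most two marks. Given $\ell$, each can be chosen in at most $2Q_\ell$ ways.
\end{itemize}
The number of pairs is thus at most $6Y'+4\sum_\ell Q_\ell^21_{3\leq Q_\ell\leq k+2}$. By the BK inequality, the Mecke formula and \eqref{eq:furc},
\begin{equation}\label{eq:sec}
\E[Y_k^2]\leq(\E Y)^2+C\,\E Y\log k.
\end{equation}
For \eqref{eq:var}, take $k=2+\E Y$ and expand $\E[(\E Y-Y_k)^2]$ using \eqref{eq:trunc} and \eqref{eq:sec}. For \eqref{eq:ui}, take $k=u$ and use $Y1_{Y\geq u\E Y}\leq2(Y-Y_k)+4Y_k^2/(u\E Y)$.
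\end{proof}

We now set up a change of scale. Let $K$ be large and dyadic, and let $T(K)$ be the dyadic number in $[\log^2K,2\log^2K)$. For large $m$, put
\[T=T(K),\qquad T'=T(2K),\qquad m'=Km/(4T').\]
Let $\Delta$ be a $Km$-cube, partitioned into $K^d$ $m$-cubes $z$. It is also a union of $4^d$ cubes of side $T'm'$, and we call the inner $2^d$ of these \emph{central}. A set $A$ is \emph{dominant} if $\pi_z(A)\geq1/2$ for all but $K^{d-1/10}$ of the cubes $z$. For a family $\mathcal A$ of disjoint sets, put
\[\mathcal E=\sum_{z\subset\Delta}\int|Q-1|\,d\pi_z.\]

\begin{lemma}\label{lem:dom}
(a) If $\mathcal E\leq K^{d-9/8}$, then $\mathcal A$ contains a dominant set.

(b) A loop drawn from the normalized measure on $m'$-loops rooted in a central cube misses a given dominant set with probability at most $K^{-10}$.
\end{lemma}
\begin{proof}
Choose $R$ so that a $\pi_z$-loop leaves the $Rm$-neighbourhood of $z$ with probability at most $1/16$. If $\pi_z(A)\geq1/8$, then by \eqref{eq:up} the part of $A$ in this neighbourhood has capacity at least $cm^{d-2}$. Apply \eqref{eq:low} twice, and then the local limit theorem to close the loop. This gives $c_0\in(0,1/8)$ such that, for equal or adjacent cubes $z,z'$,
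\begin{equation}\label{eq:glue}
\pi_z(A)\geq1/8,\quad\pi_{z'}(A')\geq1/8\quad\Longrightarrow\quad\pi_z[\ell\text{ meets both $A$ and }A']\geq c_0.
\end{equation}

(a) Call $z$ regular if $\int|Q-1|\,d\pi_z<c_0$. For regular $z$, some $A_z\in\mathcal A$ has $\pi_z(A_z)\geq1/2$. Otherwise, adding sets one at a time, we could form a union with hitting probability in $[1/8,5/8]$. The union of the other sets would have hitting probability at least $1/4$, and \eqref{eq:glue} would contradict regularity. By \eqref{eq:glue} again, $A_z=A_{z'}$ for adjacent regular cubes.

Join each ordered pair of cubes by the path that corrects the coordinates one after another. Each cube lies on at most $dK^{d+1}$ such paths, and at most $\mathcal E/c_0$ cubes are irregular. So some cube is joined by regular paths to all but $dK\mathcal E/c_0\leq K^{d-1/10}$ cubes.

(b) Up to a constant factor, the first $m'^2$ steps of the loop are those of a walk. This walk leaves $\Delta$ with probability at most $Ce^{-cT'^2}$. Cut it into $T'$ pieces of $s=\lfloor m'^2/T'\rfloor$ steps. Given the past, the position after the first $s-m^2$ steps of a piece lies in an exceptional cube with probability at most $CK^{d-1/10}m^ds^{-d/2}\leq1/2$. From any other cube of $\Delta$, the next $m^2$ steps hit the set with probability at least $c$, by \eqref{eq:low}. The probability of missing the set is therefore at most $Ce^{-cT'}\leq K^{-10}$.
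\end{proof}

The next lemma is where we use the absence of percolation.

\begin{lemma}\label{lem:crit}
There is $c_1>0$ with the following property. For every large $m$ and every $v$, the family $\mathcal A$ of clusters with at least $v$ vertices satisfies
\[\E\int|Q-1|\,d\pi_z\geq c_1.\]
\end{lemma}
\begin{proof}
For a $Tm$-cube $S$, let $\ell_S$ be chosen uniformly among the $m$-loops of $\omega$ rooted in $S$. If there is none, $\ell_S$ counts as connected to nothing. Let $\delta(m,K)$ be the probability that $\ell_S$ and $\ell_{S'}$ are not connected, for adjacent $S,S'$. Write $\ell'_S$ for the corresponding loops with parameters $(m',2K)$.

The number of $m'$-loops rooted in a central cube is at least half its mean, except with probability $K^{-10}$. Count the disconnected pairs of $m'$-loops rooted in two adjacent central cubes. The Mecke formula and Lemma~\ref{lem:dom}(b) give
\begin{equation}\label{eq:transfer}
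\delta(m',2K)\leq4\,\P[\text{no cluster is dominant}]+CK^{-10}.
\end{equation}
We claim that for large $K$ and $m$, the inequality
\begin{equation}\label{eq:hyp}
\delta(m,K)\leq K^{-5/4}
\end{equation}
is impossible. This suffices. Indeed, fix a large $K$. The claim for $(m',2K)$ and \eqref{eq:transfer} show that with probability at least $K^{-2}$ no cluster is dominant. Then $\E\mathcal E\geq K^{d-9/8-2}$ by Lemma~\ref{lem:dom}(a), and translation invariance gives the lemma.

Assume \eqref{eq:hyp}. Let $\mathcal M$ be the set of $m$-loops rooted in $\Delta$, of $\alpha\mu$-mass $\Lambda=a_mK^d$. Call the loops of $\omega$ in $\mathcal M$ \emph{terminals}, and let $N_*$ be their number. From now on $\mathcal A$ is the family of clusters $\Gamma$ with $N(\Gamma)\geq1$, and sums over $\Gamma$ range over this family.

\emph{Step 1: few terminals lie in small clusters.} Partition $\Delta$ into $Tm$-cubes, called tiles. Within a cube of $k^d$ tiles, $\ell_S$ and $\ell_{S'}$ are connected except with probability $dkK^{-5/4}$. By Markov's inequality, for $k\leq K/T$, the cluster of $\ell_S$ has at least $k^d/2$ terminals except with probability $2dkK^{-5/4}$. The number of terminals rooted in a tile is Poisson, and its expectation on the event that it exceeds twice its mean is at most $K^{-10}$. Taking $k=\lceil(2H)^{1/d}\rceil$ and summing over tiles, we obtain
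\begin{equation}\label{eq:small}
\E\sum_\Gamma N(\Gamma)1_{N(\Gamma)<H}\leq CK^{d-5/4}\sqrt H,\qquad H\geq1.
\end{equation}
When $k>K/T$, this holds because the left side is at most $\Lambda$. Similarly, for any tile $S_0$,
\begin{equation}\label{eq:outside}
\E\,\#\{\text{terminals not connected to }\ell_{S_0}\}\leq CK^{d-1/4}.
\end{equation}

\emph{Step 2: concentration.} For dyadic $q\in[K^{-d},1/2]$, mark each terminal with probability $q$. Let $U_q$ be the $\alpha\mu$-mass of the loops in $\mathcal M$ that meet no marked cluster. By the Mecke formula and \eqref{eq:small},
\[\E U_q=\E\sum_\Gamma N(\Gamma)(1-q)^{N(\Gamma)-1}\leq CK^{d-5/4}q^{-1/2}.\]
With all marks near, $U_q=\Lambda-Y/q$. So \eqref{eq:var} gives $\E[(U_q-\E U_q)_+^2]\leq Cq^{-1}K^d\log K$. Let $D_q$ be the number of terminals in unmarked clusters. Given the marked clusters, $D_q$ is Poisson with mean $(1-q)U_q\leq\Lambda$. Hence the same bound holds for $\E[(D_q-\E U_q)_+^2]$. Since $\E[D_q\mid\omega]=\sum_\Gamma N(\Gamma)(1-q)^{N(\Gamma)}$, on the event $N_*\leq2\Lambda$ we have
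\begin{equation}\label{eq:sqrt}
U_{1/2}+\sum_\Gamma\sqrt{N(\Gamma)}\leq U_{1/2}+C\sum_q\sqrt q\,\E[D_q\mid\omega]\leq CK^{d-5/4}\log K+V,
\end{equation}
where $V\geq0$ and $\E[V^2]\leq CK^d\log^3K$.

\emph{Step 3: a dominant cluster.} Put $t=(d+11)\log K$. Apply Lemma~\ref{lem:tilt} to the cluster of each terminal, through the Mecke formula. Except with probability $CK^{-10}$, we have $N_*\leq2\Lambda$ and $h(\Gamma)\leq(1+\lambda)N(\Gamma)+t/\lambda$ for all $\Gamma\in\mathcal A$ and all dyadic $\lambda\in[K^{-d},1/2]$. Choosing $\lambda\sqrt{N(\Gamma)}\in[1/4,1/2]$ gives
\begin{equation}\label{eq:akn}
h(\Gamma)\leq N(\Gamma)+5t\sqrt{N(\Gamma)}.
\end{equation}
Since $|Q-1|=Q-1+2\cdot1_{Q=0}$, it follows that
\[a_m\mathcal E\leq\sum_\Gamma h(\Gamma)-\Lambda+2U_{1/2}\leq N_*-\Lambda+5t\sum_\Gamma\sqrt{N(\Gamma)}+2U_{1/2}.\]
By \eqref{eq:sqrt} and Chebyshev's inequality,
\[\P[\mathcal E>K^{d-9/8}]\leq CK^{9/4-d}\log^5K+CK^{-10}\leq K^{-3/2}.\]
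Lemma~\ref{lem:dom}(a) and \eqref{eq:transfer} now give $\delta(m',2K)\leq(2K)^{-5/4}$. Thus \eqref{eq:hyp} passes from $(m,K)$ to $(m',2K)$.

\emph{Step 4: linking the scales.} A dominant cluster has $h(\Gamma)\geq2\Lambda/5$. If it lies in $\mathcal A$ and satisfies \eqref{eq:akn}, it has at least $\Lambda/3$ terminals. By Step 3 and \eqref{eq:outside}, the cluster of $\ell_{S_0}$ is therefore dominant except with probability $CK^{-1/4}$. Adding an $m'$-loop does not alter the choice of $\ell_{S_0}$. So the argument for \eqref{eq:transfer} shows that, for a central cube $S_1$,
\[\P[\ell_{S_0}\text{ is not connected to }\ell'_{S_1}]\leq CK^{-1/4}.\]
Now iterate, choosing the next cube $\Delta$ to have $S_1$ as a tile. The errors add up to $C\sum_j(2^jK)^{-1/4}<1$. With positive probability one cluster contains infinitely many loops. It is then infinite, because only finitely many loops meet a finite set. This contradicts $\alpha<\alpha_c$.
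\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $d\geq4$]
Use vertex marks of rate $q$, coupled increasingly in $q$. Let $G_q$ be the union of the marked clusters, and put
\[\Theta(q)=\P[0\in G_q]=\E[1-e^{-q|\Gamma(0)|}].\]
We choose large dyadic constants $L,J,R$ and then small constants $\varepsilon,q_*$, in this order. We show that $\Theta(q)\leq(q/q_*)^\varepsilon$ for all $q>0$. The theorem follows with $q=1/n$.

If the bound fails at $q_1$, let $q_0$ maximize $\Theta(q)q^{-\varepsilon}$ over $q\geq q_1$. Then $q_0<q_*$ and, with $\theta=\Theta(q_0)$,
\begin{equation}\label{eq:record}
\Theta(q)\leq(q/q_0)^\varepsilon\theta\qquad\text{for all }q\geq q_0.
\end{equation}
Put $v=1/q_0$ and $w=(q_0\theta)^{-1/d}$. Let $m$ be the dyadic number in $(w/2R,w/R]$ and let $r=m/J$. Both are large if $q_*$ is small. Let $\mathcal A$ be as in the statement of Lemma~\ref{lem:crit}. We shall contradict that lemma.

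First we bound the mean of $Q$. Let $\mathcal M$ consist of all $m$-loops and write $\Gamma=\Gamma(0)$. By mass transport,
\[a_m\,\E\int Q\,d\pi_z=m^d\,\E\big[h(\Gamma)/|\Gamma|;\,|\Gamma|\geq v\big],\qquad a_m=m^d\,\E\big[N(\Gamma)/|\Gamma|\big].\]
Use $h\leq(1+\lambda)N+\lambda^{-1}e^{\lambda h-(\lambda+\lambda^2)N}$, Lemma~\ref{lem:tilt} and $\P[|\Gamma|\geq v]\leq2\theta$. With $\lambda=R^{-d/2}$,
\begin{equation}\label{eq:mean}
\E\int Q\,d\pi_z\leq1+\lambda+C\lambda^{-1}(m/w)^d\leq1+CR^{-d/2}.
\end{equation}

Next we show that the union $G$ of the clusters in $\mathcal A$ has large capacity in a given $r$-cube $S$. Take $q=Lq_0(w/r)^d$. Then $Y=q|G_q\cap S|$ has mean at least $L$, so \eqref{eq:var} gives $|G_q\cap S|\geq\frac34\theta r^d$ except with probability $CL^{-1/2}$. Moreover,
\[\P[0\in G_q\setminus(G_{q_0}\cap G)]\leq\Theta(q)-\theta+e\,(\Theta(2q_0)-\theta)\leq L^{-1/2}\theta,\]
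by \eqref{eq:record}, if $\varepsilon$ is small.

For dyadic $1\leq t\leq r$, partition $S$ into $t$-cubes, and call such a cube $S'$ heavy if $|G_{q_0}\cap S'|>L\theta t^{d-1}r$. Take now $q=q_0(w/t)^d$. Then $Y=q|G_q\cap S'|$ has mean at least $1$, and $\Theta(q)\leq2(r/t)^{1/10}\theta$ if $\varepsilon$ is small. So \eqref{eq:ui}, with $u=\frac L2(r/t)^{9/10}$, gives
\[\E\big[|G_{q_0}\cap S'|;\,S'\text{ heavy}\big]\leq CL^{-1/2}(t/r)^{1/3}\theta t^d.\]
Let $F$ be the set of points of $G_{q_0}\cap G\cap S$ that lie in no heavy cube. Sum the last bound over $S'$ and $t$. By Markov's inequality, $|F|\geq\theta r^d/2$ except with probability $CL^{-1/2}$. On this event,
\[\Capa(G\cap S)\geq\frac{|F|}{\max_{x\in F}\sum_{y\in F}g(x,y)}\geq\frac{\theta r^d/2}{C\sum_tt^{2-d}L\theta t^{d-1}r}\geq\frac cL\,r^{d-2}.\]

Partition $\Z^d$ into $r$-cubes and run an independent walk for $m^2=J^2r^2$ steps. Except with probability $CL^{-1/2}$, it is in a cube satisfying this capacity bound at half or more of the times $ir^2$, $i<J^2$. By \eqref{eq:low}, each such time gives a conditional probability at least $c/L$ of hitting $G$ in the next $r^2$ steps. Hence
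\[\E\,\pi_z[Q=0]\leq CL^{-1/2}+Ce^{-cJ^2/L}.\]
Together with \eqref{eq:mean}, this gives $\E\int|Q-1|\,d\pi_z\leq C(L^{-1/2}+e^{-cJ^2/L}+R^{-d/2})<c_1$, the desired contradiction.
\end{proof}

\section{Three dimensions: crossing probabilities stay away from one}\label{sect:3d}
Here $d=3$. The proof of Theorem~\ref{thm:3d} glues crossing clusters by larger loops. The difficulty is that a path of diameter $s$ may have capacity as small as $s/\log s$, so that loops of size $s$ miss it. Lemma~\ref{lem:fat} shows that a crossing cluster is unlikely to be so thin.

\begin{rem}\label{rem:sharp}
Theorem~\ref{thm:3d} gives $\alpha_1\geq\alpha_c$. For $\alpha>\alpha_c$, the infinite cluster meets $B(0,n)$ with probability tending to $1$. Hence $\alpha_1=\alpha_c$ on $\Z^3$.
\end{rem}

Call a loop \emph{$s$-fat} if its diameter lies in $(10s,20s]$ and its capacity is at least $\kappa s$, where $\kappa$ is fixed by the next lemma.

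\begin{lemma}\label{lem:loops}
There exist $\kappa>0$ and a dyadic $s_0$ such that the following holds for $s\geq s_0$. If $|x-y|=14s$, $A\subset B(x,s)$ and $A'\subset B(x,s)\cup B(y,s)$, then
\begin{align}
\mu(\ell\text{ meets }A,\ \diam\ell>s/2)&\leq C\Capa(A)/s,\label{eq:3up}\\
\mu(\ell\text{ is $s$-fat and meets $A$ and }A')&\geq c\Capa(A)\Capa(A')/s^2.\label{eq:3low}
\end{align}
For $A'=B(y,s)$, the last bound is at least $c\Capa(A)/s$.
\end{lemma}
\begin{proof}
By \cite[Lemma~2.7(a)]{CS}, the loops meeting both $A\subset B(0,n)$ and $\partial B(0,2n)$ have mass at most $C\Capa(A)/n$. Covering $B(x,s)$ by boundedly many balls of radius $s/10$ gives \eqref{eq:3up}.

By \cite[Theorem~1.2]{Ch1}, $\Capa(X[0,s^2])/s$ converges in law to a multiple of the capacity of a Brownian path, which is almost surely positive. So for small $\kappa$, with probability at least $c$, the set $X[0,s^2]$ stays in $B(X_0,s)$ and has capacity at least $\kappa s$.

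Let $D$ be the $3s$-neighbourhood of the segment $[x,y]$. For the walk killed outside $D$, the heat kernel at times of order $s^2$ is at least $cs^{-3}$, subject to parity, between points of $B(x,2s)\cup B(y,2s)$. In particular \eqref{eq:low} holds there for the killed walk. Start from a root in $B(x,s)$, stay in $D$, and perform four tasks, each within $s^2$ steps: hit $A$, trace a piece as in the previous paragraph, hit $A'$, and visit $B(y,s)$. Then return to the root at a given even time $n\in[5s^2,10s^2]$. This has probability at least $c\Capa(A)\Capa(A')s^{-5}$ and produces an $s$-fat loop. Sum over roots, and over $n$ with weight $1/n$.
\end{proof}

Fix $x_0\in\Z^3$ and a height function $\rho(x)=|x-x_0|$ or $\rho(x)=-|x-x_0|$. The height of a set is the maximum of $\rho$ on it. An \emph{$s$-window} is an interval $(r,r+100s]$, required to lie in $(-\infty,0]$ for the second choice of $\rho$. Thus, whenever $\rho(x)\leq r+80s$ and $t\leq s$, there is $y$ with
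\begin{equation}\label{eq:climb}
|y-x|=14t,\qquad\rho(y)=\rho(x)+14t.
\end{equation}
A \emph{window loop} is a loop whose height lies in the window. Let $A$ be a set and $\xi$ a deterministic family of loops, all of height at most $r$. Let $F_s$ be the event that both of the following hold:
\begin{itemize}
\item[(i)] $\xi$ and the window loops of $\omega$ of diameter at most $s$ connect $A$ to a point of height greater than $r+99s$;
\item[(ii)] $\xi$ and the window loops of $\omega$ of diameter at most $20s$ do not connect $A$ to an $s$-fat window loop of $\omega$.
\end{itemize}

\begin{lemma}\label{lem:fat}
There is a dyadic $L>200$ such that $\P[F_s]\leq1-200/L$ for all $s=s_0L^j$, $j\geq0$, and all $\rho,r,A,\xi$ as above.
\end{lemma}

The bound iterates over $i$ consecutive windows. In each window, add to $\xi$ the loops of diameter at most $s$ from the earlier windows. Different windows contain independent loops. A chain of loops of diameter at most $s$ that rises above a window gives (i) there, by stopping it before its first loop of greater height. Hence
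\begin{equation}\label{eq:iter}
\P\left[\begin{array}{l}\text{$\xi$ and loops of diameter $\leq s$ take $A$ across all $i$ windows, but $\xi$ and loops of}\\ \text{diameter $\leq20s$ from these windows connect $A$ to no $s$-fat loop among them}\end{array}\right]\leq\Big(1-\frac{200}L\Big)^i.
\end{equation}

\begin{proof}
Let $s=s_0$ and reveal the loops of diameter at most $s$. If (i) holds, $A$ is connected to a point with height in $(r+50s,r+51s]$. By \eqref{eq:3low}, an $s$-fat loop visits this point with probability at least $c/s_0$, and it is a window loop. This proves the bound for $j=0$ if $L$ is large.

Assume the bound at scale $\sigma=s/L$. Let $A_1$ be the set connected to $A$ by $\xi$ and the loops of $\omega$ with diameter at most $\sigma$ and height in $(r,r+s]$. Let $u$ be the $\alpha\mu$-mass of the window loops that meet $A_1$ and are $t$-fat for some dyadic $t\in[\sigma,s]$. One of the events
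\[E_1=\{A_1\text{ has height}>r+s-\sigma\},\qquad E_2=E_1^c\cap\{u\geq1\},\qquad E_3=E_1^c\cap\{u<1\}\]
has probability at least $1/3$.

Suppose it is $E_3$. For dyadic $t\in(\sigma,s]$, a window loop with diameter in $(t/2,t]$ can meet $A_1$ only above height $r-t$. Cut this part of $A_1$ into pieces by $t$-cubes. By \eqref{eq:3up}, \eqref{eq:3low} and \eqref{eq:climb}, the mass of such loops meeting a piece is at most $C$ times the mass of the $t$-fat window loops meeting it. A $t$-fat loop meets boundedly many pieces. So the window loops with diameter in $(\sigma,s]$ that meet $A_1$ have mass at most $Cu$. On $E_3$, with conditional probability at least $c$, none of them is present. Then $A_1$ is the whole set connected to $A$ in (i), and (i) fails. Thus $\P[F_s]\leq1-c$.

In the other two cases, let $t_*$ be the least dyadic $t\in[\sigma,s]$ such that $\xi$ and the window loops of $\omega$ with diameter at most $20t$ and height at most $r+30s$ connect $A$ to a $t$-fat loop among these window loops. It exists with probability at least $1/10$. For $E_2$ this follows from $u\geq1$. For $E_1$ it follows from \eqref{eq:iter} at scale $\sigma$, since $(1-200/L)^{\lfloor L/100\rfloor}\leq1/5$.

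If $t_*=s$, then (ii) fails. If $t_*=t<s$, condition on the loops of diameter at most $20t$, and let $\ell$ be a $t$-fat loop as above. We insert an intermediate loop to gain a logarithm, as in \cite[Section~6.1]{CS}. For dyadic $t'\in[2t,s]$, the loop $\ell$ lies above height $r-10t'$ and has capacity at least $ct$ in some $t'$-cube. By \eqref{eq:3low} and \eqref{eq:climb}, it is met by a $t'$-fat window loop of $\omega$ with probability at least $ct/t'$. Let $t_1$ be the largest $t'\leq s/2$ for which this happens, or $t$ if there is none. Summing the tail probabilities gives $\E t_1\geq ct\log(s/t)$. The $s$-fat loops are still unrevealed, and by the same estimate an $s$-fat window loop meets the $t_1$-fat one with probability at least $ct_1/s$. All heights involved are at most $r+60s$. So (ii) fails with conditional probability at least $c(t/s)\log(s/t)\geq c(\log L)/L$.

In every case $\P[F_s]\leq1-c(\log L)/L$, with $c$ independent of $L$. It remains to take $L$ large.
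\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
Let $k$ be a large integer and $s=s_0L^j$. Put $s'=Ls$, $R=\lceil\log^2k\rceil$ and $b=Rs'$. We show that the inequality
\begin{equation}\label{eq:cross}
\P[\text{loops of diameter at most $s$ connect }B(0,s)\text{ to }\partial B(0,20kb)]\geq1-k^{-10}
\end{equation}
forces percolation, and so is false. This suffices. By \eqref{eq:3up}, with probability at least $c(k)$ no loop of diameter greater than $s$ meets $B(0,20kb)$, independently of the smaller loops. So with probability at least $c(k)k^{-10}$, the annulus is not crossed at all. For a given $n$, choose $s\in[n,s_0Ln]$.

Assume \eqref{eq:cross}. For $z\in\Z^3$, let $\ell_z$ be the first $s$-fat loop of $\omega$, in a fixed order, that meets $B(bz,b)$ and is connected to $\partial B(bz,20kb)$ by loops of diameter at most $20s$. Apply \eqref{eq:iter} with $\rho(x)=-|x-bz|$, $A=\partial B(bz,20kb)$ and consecutive windows in $(-b,-s]$, conditioning on the loops of lower height. It shows that $\ell_z$ exists except with probability $k^{-10}+e^{-cR}$.

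Next take $\rho(x)=|x|$ and apply \eqref{eq:iter} at scale $s'\geq20s$, with windows in $(ib,(i+1)b]$ and with $A$ an $s$-fat loop of height at most $ib$. By the Mecke formula and \eqref{eq:3up}, a union bound over these loops and over $i\leq3k$ costs a factor $Ck(kR)^3$. For the rest of this argument, form clusters using only loops inside $B(0,5kb)$, starting with those of diameter at most $20s'$. With probability tending to $1$ as $k\to\infty$, uniformly in $s$, the following holds:
\begin{itemize}
\item[$(*)$] For each $|z|\leq3k$ the loop $\ell_z$ exists, and for each $i$ with $|z|+2\leq i\leq3k$ its cluster contains an $s'$-fat loop with height in $(ib,(i+1)b]$.
\end{itemize}

Condition on the loops of diameter at most $20s'$, and suppose that $(*)$ holds. Split the $4b$-fat loops of $\omega$ into $I=\lceil4\log_2k\rceil$ independent Poisson processes of equal intensity, and add them in $I$ rounds. Put $r_p=3k-p\lfloor\sqrt k\rfloor$. Let $\mathcal U_p$ be the set of clusters after $p$ rounds that contain some $\ell_z$ with $|z|\leq r_p$. Then $|\mathcal U_0|\leq k^4$.

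If only one member of $\mathcal U_p$ contains an $\ell_z$ with $|z|\leq r_{p+1}$, then $|\mathcal U_{p+1}|=1$. Otherwise let $\Gamma\neq\Gamma'$ be two such members, and let $r_{p+1}+2\leq i\leq r_p$. We claim that some ball $B(bz,4b)$ with $|z|=i$ contains two sets of capacity at least $\kappa s$, one in $\Gamma$ and one in another member of $\mathcal U_p$. If no $\ell_z$ with $|z|=i$ lies in $\Gamma$, use $(*)$ for $\Gamma$. If all of them do, use $(*)$ for $\Gamma'$. In the remaining case, there are two neighbouring points $z,z'$ on the sphere of radius $i$ with $\ell_z$ in $\Gamma$ and $\ell_{z'}$ not in $\Gamma$.

By \eqref{eq:3low}, the $4b$-fat loops joining these two sets have mass at least $cR^{-2}$. Each such loop serves boundedly many values of $i$. Hence the next round joins $\Gamma$ to another member of $\mathcal U_p$, except with probability $\exp(-c\sqrt k/(R^2I))$. If this happens for every such $\Gamma$, then $|\mathcal U_{p+1}|\leq|\mathcal U_p|/2$. By a union bound, $|\mathcal U_I|=1$ with probability tending to $1$.

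Since $r_I\geq2k$, with probability tending to $1$ all the loops $\ell_z$ with $|z|\leq2k$ exist and are connected inside $B(0,5kb)$. This event depends only on the loops inside $B(0,25kb)$. The corresponding events centred at the points of $2kb\Z^3$ form a site percolation whose range of dependence does not depend on $k$ or $s$. Neighbouring open sites share a loop $\ell_z$. For large $k$, the open sites percolate by \cite{LSS}, and so does $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $d=3$]
Let $\gamma$ be an integer much larger than $\beta/\eta$. For $1\leq j\leq J$, consider the annulus $A_j=\{\gamma^{2j}\leq|x|\leq\beta\gamma^{2j}\}$ and the region $R_j=\{\gamma^{2j-1}<|x|\leq\gamma^{2j+1}\}$. Call $j$ blocked if the loops contained in $R_j$ do not cross $A_j$. These events are independent, and each has probability at least $\eta$ by Theorem~\ref{thm:3d}. So at least $\eta J/2$ indices are blocked, except with probability $e^{-cJ}$.

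Let $f(\ell)$ count the indices $j\leq J$ such that $\ell$ meets $A_j$ and leaves $R_j$. Summing \eqref{eq:3up} over the least such index gives $\mu(f\geq i)\leq CJ\beta\gamma^{-i}$ for $i\geq1$. Therefore
\[\P\Big[\sum_{\ell\in\omega}f(\ell)\geq\eta J/2\Big]\leq\exp\Big(-\frac{\eta J}2+\alpha\int(e^f-1)\,d\mu\Big)\leq e^{-\eta J/4}.\]
If $0$ is connected to $\partial B(0,\gamma^{2J+1})$, every blocked index is counted by some loop of $\omega$. This connection thus has probability at most $2e^{-cJ}$. Since a cluster with $n$ vertices has radius at least $cn^{1/3}$ for $n\geq2$, the theorem follows.
\end{proof}

\end{document}
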